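# Forcing the linearity of the Mitchell order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every model of GCH has a cofinality-preserving class forcing extension in which GCH and $V=\mathrm{HOD}$ hold, the Mitchell order on normal measures is linear, and all supercompact and extendible cardinals are preserved. In particular, a supercompact cardinal can carry exactly one normal measure concentrating on nonmeasurable cardinals. This answers a question of Solovay, Reinhardt and Kanamori, and proves Goldberg's conjecture that linearity of the Mitchell order is consistent with an extendible cardinal. The proof uses no inner model theory and no iteration hypothesis.

## 1. Introduction

Friedman's outer model programme aims to force the structural features of canonical inner models while keeping large cardinals that inner model theory cannot reach. Brooke-Taylor [3] did this for GCH together with a definable well-order of the universe. We do it for a feature that until now has come only from comparison of inner models.

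For normal measures $U,W$ on $\kappa$, write $U\lhd W$ if $U\in\mathrm{Ult}(V,W)$. This is the *Mitchell order*, and it is well-founded. It is *linear* if any two distinct normal measures on the same cardinal are comparable. Linearity implies that each measurable cardinal has exactly one normal measure concentrating on nonmeasurables, and that the least measurable has exactly one normal measure.

### Previous results

Solovay, Reinhardt and Kanamori [17] asked whether a $2^\kappa$-supercompact cardinal $\kappa$ must carry more than one normal measure concentrating on nonmeasurables.

Linearity holds in the models of Kunen [13] and Mitchell [16] and in later canonical inner models. No such model with a supercompact cardinal is known. Goldberg [8] derived linearity from his Ultrapower Axiom, which gives a negative answer to the question conditional on an unproved iteration hypothesis. He conjectured that linearity is consistent with an extendible cardinal. He also noted that even forcing the least measurable to have a unique normal measure was an open problem [9, §2.1].

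Over an arbitrary ground model, Apter, Cummings and Hamkins [1] reduced the number of normal measures on $\kappa$ to $\kappa^+$. Results giving smaller numbers start from a model that already has few measures. Friedman and Magidor [6] force over $L[U]$, and Kaplan [11] splits each existing measure into a prescribed number. Apter, Kaplan and Poveda [2] assume that the relevant very large cardinals have unique normal measures of order $0$. Kaplan [12] preserves the Ultrapower Axiom when forcing over canonical models, up to a strong cardinal.

### New results

**Main Theorem.** *Assume ZFC + GCH. There is a definable class forcing $\mathbb P$ such that, for every generic $G\subseteq\mathbb P$:*

1. *$V[G]$ satisfies ZFC + GCH + $V=\mathrm{HOD}$ and has the same cofinalities as $V$.*
2. *The Mitchell order is linear in $V[G]$.*
3. *Every supercompact cardinal remains supercompact, and every extendible cardinal remains extendible.*

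*Moreover:*

4. *If $\lambda$ is a limit ordinal and $j:V_\lambda\to V_\lambda$ is a nontrivial elementary embedding, then some condition forces that $j$ extends to an elementary embedding of $V_\lambda^{V[G]}$ into itself.*

GCH can be forced while preserving a supercompact [15] or an extendible cardinal [19]. This gives the following.

**Corollary 1.1.** *If ZFC with a supercompact (respectively, extendible) cardinal is consistent, it remains consistent when we add GCH, $V=\mathrm{HOD}$ and linearity of the Mitchell order.*

The theorem also supplies the hypothesis assumed in [2]. For example, suppose GCH holds, there are $n$ supercompacts with no measurable above them, and each has a unique normal measure of order $0$. By [2], in a forcing extension these are the first $n$ measurables and the first $n$ strongly compacts, and each has exactly one normal measure. Apply this to our model, truncated if necessary at the next measurable.

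**Corollary 1.2.** *Relative to $n$ supercompact cardinals, it is consistent that the first $n$ measurable cardinals are strongly compact and each carries exactly one normal measure.*

We do not obtain the full Ultrapower Axiom, and we do not claim that $\mathbb P$ preserves every measurable cardinal.

### The method

A *candidate* will be a ground model normal measure on $\kappa$, together with a filter that prescribes how to lift it through the forcing below $\kappa$. At each inaccessible $\kappa$ we force in two steps.

The first step chooses a generic chain of candidates, each lying in the ultrapowers of the later ones. The second step ensures that every normal measure of the extension extends a candidate on the chain, and that its ultrapower sees the true generic objects at $\kappa$. The candidate then determines the measure, by a formula that the later ultrapowers can evaluate. Large cardinals survive because it is dense to put a candidate derived from a very strong embedding on top of the chain.

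The first step combines Todorčević's $\in$-chains of models [18] with the branch-protecting conditions of the Kurepa tree forcing used in [3]. The second draws on the fusion and self-coding arguments of Friedman–Thompson [7] and Friedman–Magidor [6], and on the generic function of Kaplan's splitting forcing [11]. The coding for $V=\mathrm{HOD}$ is Brooke-Taylor's, and it plays no role in (2)–(4).

## 2. Preliminaries

Throughout, $V$ satisfies GCH, and $q\le p$ means that $q$ is stronger. For an infinite cardinal $\nu$, call a poset *$\nu$-good* if it has a dense subset in which every directed family of size at most $\nu$ has a lower bound. Such a poset is ${\le}\nu$-strategically closed, so it adds no $\nu$-sequences.

We use the standard theory of Easton iterations and lifted embeddings [5]. In particular, $j:M\to N$ lifts to $M[G]\to N[J]$ whenever $j[G]\subseteq J$. Also, if $M$ is closed under $\nu$-sequences and $G$ is $V$-generic for a poset in $M$ of size at most $\nu$, then $M[G]$ is closed under $\nu$-sequences in $V[G]$.

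We quote three further results.

**Fact 2.1** (a case of Hamkins's Gap Forcing Theorem [10]). *Let $V[G]$ be a set forcing extension by $\mathrm{Add}(\omega,1)*\dot{\mathbb Q}$, where $\dot{\mathbb Q}$ is forced to be ${\le}\omega_1$-strategically closed. If $j$ is the ultrapower embedding of $V[G]$ by a normal measure, then $j(x)\in V$ and $j\restriction x\in V$ for every $x\in V$.*

**Fact 2.2** (Laver [14]). *Suppose $\kappa$ is supercompact, $\lambda\ge\kappa$ and $x\in H(\lambda^+)$. There are $j:V\to M$ and $f:\kappa\to V_\kappa$ such that $\mathrm{crit}(j)=\kappa$, $j(\kappa)>\lambda$, ${}^\lambda M\subseteq M$ and $j(f)(\kappa)=x$.*

**Fact 2.3** ([3, §2]). *Assume GCH and let $c$ be an infinite successor cardinal. Then $\mathrm{Add}(c,c^+)$ forces $\neg\diamondsuit^*_c$, and the following poset forces $\diamondsuit^*_c$. Conditions are pairs $(X,\alpha)$ with $\emptyset\ne X\subseteq{}^c2$, $|X|<c$ and $\alpha<c$. The order is $(Y,\beta)\le(X,\alpha)$ if $Y\supseteq X$, $\beta\ge\alpha$ and $\{f\restriction\alpha:f\in Y\}=\{f\restriction\alpha:f\in X\}$. Both posets have size $c^+$ and preserve cofinalities and GCH.*

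Let $\mathbb C_c$ be the lottery sum of these two posets. Taking unions and suprema shows that it is $\nu$-good for every $\nu<c$.

**Reflections.** Let $\kappa$ be inaccessible and $x\in H(\kappa^+)$. Choose a surjection $e:\kappa\to\mathrm{trcl}(\{x\})$ with $e(0)=x$. For $0<\alpha<\kappa$, let $x^\alpha$ be the image of $x$ under the Mostowski collapse of $e[\alpha]$. Different choices of $e$ give the same value on a club. If $j$ has critical point $\kappa$, then
$$j(\alpha\mapsto x^\alpha)(\kappa)=x.$$
For an ordinal $i<\kappa^+$, the map $\alpha\mapsto i^\alpha$ is the usual canonical function. Thus $i^\alpha<\alpha^+$, and if $i\ne l$ then $i^\alpha\ne l^\alpha$ on a club.

## 3. The forcing

The *coding points* are the cardinals $\gamma^{+5}$, where $\gamma$ is an uncountable limit cardinal. Let $\mathbb P$ be the Easton support iteration of length Ord which uses

- $\mathrm{Add}(\omega,1)$ at stage $0$,
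- $\mathbb C_c$ at each coding point $c$,
- the poset $\mathbb Q_\kappa$ defined below at each inaccessible $\kappa$,

and is trivial elsewhere. We regard conditions as functions on their supports, and we use names of least possible hereditary size. The poset $\mathbb Q_\kappa$ adds a set $g_\kappa$ and a function $d_\kappa$ with domain $\kappa$.

The definition is by recursion, together with Proposition 3.8. Fix an inaccessible $\kappa$. Inductively, $\mathbb P_\alpha\in V_\kappa$ for $\alpha<\kappa$, and
$$V_1=V[G_\kappa]$$
satisfies GCH and has the same cofinalities as $V$. (The symbols $V_1,V_2,V_3$ will always denote forcing extensions.)

### 3.1 Candidates

Let $\chi=\kappa^{+\omega+1}$. An *embedding at $\kappa$* is an elementary embedding $j:H(\chi)^V\to M$ that belongs to $V$, has critical point $\kappa$, and has transitive target $M$. Each normal measure $U\in V$ on $\kappa$ gives one, the ultrapower $j_U:H(\chi)^V\to M_U$. Put
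$$N_U=H(\kappa^{++})^{M_U[G_\kappa]}.$$
In $V_1$, this set is transitive, has size $\kappa^+$, and is closed under $\kappa$-sequences.

Suppose $j:H(\chi)^V\to M$ is an embedding at $\kappa$ with derived measure $U=\{B\subseteq\kappa:\kappa\in j(B)\}$. The *factor map* $k:M_U\to M$ is given by $k(j_U(f)(\kappa))=j(f)(\kappa)$. Both models contain $H(\kappa^+)^V$, so $k$ fixes all ordinals up to and including $\kappa^+$. It lifts to
$$k:M_U[G_\kappa]\to M[G_\kappa],$$
and both of these models contain $H(\kappa^+)^{V_1}$. Every element of $N_U$ is coded by a subset of $\kappa^+$, so
$$k\restriction N_U=\mathrm{id}.\tag{1}$$

A *local code* is a sequence $\varphi=\langle\varphi_\alpha:\alpha<\kappa\rangle\in V$ with $\varphi_\alpha\subseteq\mathbb P_{\alpha+1}$. It defines the set
$$L_\varphi=\{\alpha<\kappa:G_{\alpha+1}\cap\varphi_\alpha\ne\emptyset\}.$$

**Definition.** In $V_1$, a *candidate* is a pair $a=(i_a,H_a)$ with the following properties.

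- $i_a<\kappa^+$. We call $i_a$ the *colour* of $a$.
- $H_a$ is a proper filter on $\kappa$.
- $U_a=H_a\cap V$ belongs to $V$ and is a normal measure there.
- Every $Y\subseteq\kappa$ in $V_1$ is equal modulo $H_a$ to some $L_\varphi$.

Write $N_a=N_{U_a}$.

**Lemma 3.1.**

(a) *Let $M$ be the target of an embedding at $\kappa$. The candidates of $M[G_\kappa]$, defined over the ground model $M$, are exactly the candidates that belong to $M[G_\kappa]$. For these, $M[G_\kappa]$ computes $N_a$ correctly.*

(b) *For candidates $a,b$ we have $a\notin N_a$, and $a\in N_b$ implies $N_a\subseteq N_b$.*

*Proof.* (a) The models $M$ and $V$ have the same $H(\kappa^+)$, and so do $M[G_\kappa]$ and $V_1$. Also $M\subseteq V$. So for the first assertion we need only check that $U_a\in M$ when $a\in M[G_\kappa]$.

In that case $U_a=H_a\cap H(\kappa^+)^V$ has a name $\tau\in M$. Some $p\in G_\kappa$ forces over $V$ that $\tau=\check U_a$. Hence $U_a=\{B\subseteq\kappa:p\Vdash\check B\in\tau\}\in M$.

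The set $N_a$ is computed from $G_\kappa$ and $\mathrm{Ult}(V_\kappa,U_a)$, and this ultrapower is the same in $M$ and $V$.

(b) Suppose $a\in N_b$ and apply (a) to $M_{U_b}$. We get $U_a\in M_{U_b}$, so $U_a\neq U_b$ and $a\ne b$. Moreover $M_{U_b}[G_\kappa]$ sees that $N_a$ is transitive and has size $\kappa^+$. Thus $N_a\subseteq N_b$. ∎

A *chain* is a set $X$ of candidates such that $a\in N_b$ or $b\in N_a$ for all distinct $a,b\in X$. Distinct members of a chain have distinct measures.

### 3.2 The first step: a generic chain

Work in $V_1$. A *pattern* is a triple $(i,y,z)$, where $i<\kappa^+$ and $y,z\subseteq\mathcal P(\kappa)$ have size at most $\kappa$. Patterns belong to $H(\kappa^+)$. A candidate $a$ *matches* $(i,y,z)$ if
$$i_a=i,\qquad y\subseteq H_a,\qquad z\cap H_a=\emptyset.$$

**Definition.** The poset $\mathbb A$ consists of pairs $(s,X)$ such that $s$ is a set of at most $\kappa$ patterns, $X$ is a chain of size at most $\kappa$, and no member of $X$ matches a member of $s$. It is ordered by reverse inclusion in both coordinates.

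We have $\mathbb A\subseteq H(\kappa^{++})$. The coordinatewise union of a directed family of at most $\kappa$ conditions is a condition. By Lemma 3.1, the version of $\mathbb A$ computed in $M[G_\kappa]$ is $\mathbb A\cap M[G_\kappa]$. In particular, the version in $M_U[G_\kappa]$ is $\mathbb A\cap N_U$.

For a generic $K\subseteq\mathbb A$, put
$$g=\bigcup_{(s,X)\in K}s,\qquad \mathcal X=\bigcup_{(s,X)\in K}X.$$
Then $\mathcal X$ is a chain. Say that $Y\subseteq\kappa$ is *$i$-listed* if $(i,\emptyset,\{Y\})\in g$. An $i$-listed set belongs to $H_a$ for every $a\in\mathcal X$ of colour $i$.

**Lemma 3.2.** *$K$ is the set of $(s,X)\in\mathbb A$ such that $s\subseteq g$ and no member of $X$ matches a pattern in $g$.*

*Proof.* Members of $K$ have this property because $K$ is a filter.

For the converse, first consider any condition $(s,X)$ and any candidate $a\notin X$. For each $b\in X$ of colour $i_a$, choose a set in $H_a\triangle H_b$. Let $y$ consist of the chosen sets that lie in $H_a$, and let $z$ consist of the others. The pattern $(i_a,y,z)$ is matched by $a$ and by no member of $X$, so it can be added to $s$. By density, every candidate outside $\mathcal X$ matches a pattern in $g$.

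Thus a condition $(s,X)$ with the stated property has $s\subseteq g$ and $X\subseteq\mathcal X$. These inclusions are witnessed by at most $\kappa$ members of $K$. By closure and genericity, those members have a lower bound in $K$, and it extends $(s,X)$. ∎

**Lemma 3.3.** *Let $U\in V$ be a normal measure on $\kappa$, and let $i<\kappa^+$. In an outer model of $V_1[K]$, let $W$ be a proper filter on $\kappa$ that includes $U$ and contains every $i$-listed set. Then some $a\in\mathcal X$ satisfies $U_a=U$, $i_a=i$ and $H_a\subseteq W$.*

*Proof.* Let $(s,X)$ be a condition. For each $b\in X$ with $U_b\ne U$, choose $B_b\in U\setminus U_b$. Since $|\mathbb P_\kappa|=\kappa$, these sets all lie in a subfamily of $U$ that belongs to $V$ and has size at most $\kappa$. Let $B\in U$ be its diagonal intersection. Each $B\setminus B_b$ is bounded, so
$$\kappa\setminus B\in H_b\quad\text{for all }b\in X\text{ with }U_b\ne U.$$

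If $X$ has no member with measure $U$ and colour $i$, we can therefore extend $s$ so that $\kappa\setminus B$ is $i$-listed. But the existence of $W$ shows that no complement of a member of $U$ is $i$-listed by $g$. By density, $\mathcal X$ has a member $a$ with measure $U$ and colour $i$.

Now let $Y\in H_a$. If $(s,X)$ is a condition with $a\in X$, then $a$ is the only member of $X$ with measure $U$. With $B$ as above, we can extend $s$ so that $Y\cup(\kappa\setminus B)$ is $i$-listed. By density, $Y\cup(\kappa\setminus B)\in W$ for some $B\in U$. Hence $Y\in W$. ∎

**Lemma 3.4.** *Let $j:H(\chi)^V\to M$ be an embedding at $\kappa$ with derived measure $U$. Let $a\in M[G_\kappa]$ be a candidate with $U_a=U$. If $D\in M_U[G_\kappa]$ is dense in $\mathbb A\cap N_U$, then $D\in M[G_\kappa]$, and $D$ is predense below $(\emptyset,\{a\})$ in $\mathbb A\cap M[G_\kappa]$.*

*Proof.* Let $k$ be the factor map. By (1), $D=k(D)\cap N_a\in M[G_\kappa]$.

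Any condition of $M[G_\kappa]$ below $(\emptyset,\{a\})$ extends to some $(s,X)\in k(D)$. Put $X_0=X\cap N_a$. Both $s$ and $X_0$ belong to $N_a$, so $k$ fixes them. In $M[G_\kappa]$, the set $k(D)$ contains a condition whose first coordinate is $s$ and whose chain includes $X_0$. By elementarity there is $(s,X')\in D$ with $X'\supseteq X_0$.

If $b\in X\setminus X_0$, then $b=a$ or $a\in N_b$. In either case $X'\subseteq N_a\subseteq N_b$. So $X\cup X'$ is a chain, and $(s,X\cup X')$ is a common extension of $(s,X)$ and $(s,X')$. ∎

Call $\kappa$ *active* if $\mathbb A$ forces that $\kappa^{++}$ is preserved. If $\kappa$ is active, the first step of $\mathbb Q_\kappa$ is $\mathbb A$. Otherwise the first step is trivial, and we let $g$ be the set of all patterns, so that every set is $i$-listed for every $i$.

In both cases put $g_\kappa=g$, and let $V_2$ be the resulting extension of $V_1$. It has the same $H(\kappa^+)$ as $V_1$.

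### 3.3 The second step: a tree forcing

Work in $V_2$. For each pattern $x$, let
$$Z_x=\{\alpha<\kappa:\alpha\text{ is inaccessible, and }(x^\alpha\in g_\alpha\iff x\in g)\}.$$
For $i<\kappa^+$, let $F_i$ be the normal filter generated by the clubs, the $i$-listed sets, and all the sets $Z_x$. Explicitly, $Y\in F_i$ if $Y$ includes, modulo a club, a diagonal intersection of $\kappa$ generators. We allow $F_i$ to be improper. It is $\kappa$-complete and does not depend on the choice of reflections.

Let $\mathbb T$ be the tree of sequences $t$ of length less than $\kappa$ such that $t(\alpha)<\alpha^+$ for inaccessible $\alpha$, and $t(\alpha)=0$ for other $\alpha$. For a subtree $T$ and $t\in T$, put $\mathrm{succ}_T(t)=\{\xi:t^\frown\xi\in T\}$.

**Definition.** The poset $\mathbb R$ consists of the nonempty $T\subseteq\mathbb T$ with the following properties, ordered by inclusion.

- **(R1)** $T$ is closed under initial segments and under increasing unions of length less than $\kappa$.
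- **(R2)** If $t\in T$ has length $\alpha$, then either $\mathrm{succ}_T(t)$ is a singleton, or $\alpha$ is inaccessible and $\mathrm{succ}_T(t)$ is co-bounded in $\alpha^+$.
- **(R3)** There is a club $C\subseteq\kappa$ such that $\mathrm{succ}_T(t)$ is co-bounded whenever the length of $t\in T$ is an inaccessible in $C$.
- **(R4)** For every $i<\kappa^+$, the following set belongs to $F_i$:
$$E_i(T)=\{\alpha<\kappa:\text{if }\alpha\text{ is inaccessible and }d_\alpha\in T,\text{ then }d_\alpha{}^\frown i^\alpha\in T\}.$$

The full tree $\mathbb T$ is a condition. By (R1) and (R2), every member of a condition has extensions in it of all greater lengths below $\kappa$. If $t\in T\in\mathbb R$, then the set $T_t$ of members of $T$ comparable with $t$ is a condition.

Note that $\mathbb R\subseteq H(\kappa^+)^{V_1}$, and that $\mathbb R$ is determined by $H(\kappa^+)^{V_1}$, $G_\kappa$ and $g$.

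**Lemma 3.5.** *Let $\nu<\kappa$ be an infinite cardinal. The conditions having exactly one member of length $\nu$ are dense. The intersection of a directed family of at most $\nu$ such conditions is a condition.*

*Proof.* For density, pass from $T$ to some $T_t$.

The intersection satisfies (R1). Let $t$ be a member of length $\alpha$. Its successor set is the intersection of a directed family of at most $\nu$ nonempty successor sets. If one of these is a singleton, directedness puts it inside all the others. Otherwise $\alpha\ge\nu$ is inaccessible, and an intersection of at most $\alpha$ co-bounded subsets of $\alpha^+$ is co-bounded.

This proves (R2), and (R3) follows by intersecting the clubs. Property (R4) follows from the $\kappa$-completeness of each $F_i$. ∎

A generic filter therefore determines a unique function $d=d_\kappa$ on $\kappa$ that is a branch through all of its trees. Conversely,
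$$\text{the generic filter is }\{T\in\mathbb R:d\text{ is a branch through }T\}.\tag{2}$$
Indeed, suppose $T'$ forces that $d$ is a branch through $T$. For each $t\in T'$, the condition $T'_t$ forces $t\subseteq d$, so $t\in T$. Thus $T'\le T$.

**Lemma 3.6 (Fusion).** *Let $\langle D_\alpha:\alpha<\kappa\rangle$ be dense open subsets of $\mathbb R$, and let $T\in\mathbb R$. There are $T^*\le T$ and a club $C$ such that $T^*_t\in D_\alpha$ whenever $\alpha\in C$ and $t\in T^*$ has length $\alpha+1$.*

*Proof.* For $\xi<\kappa$ we construct decreasing conditions $T^\xi$, decreasing clubs $C_\xi$ witnessing (R3) for $T^\xi$, and a continuous increasing sequence of ordinals $\alpha_\xi\in C_\xi$. All later trees will agree with $T^\xi$ on sequences of length at most $\alpha_\xi+1$. Start with $T^0=T$ and any suitable $C_0$ and $\alpha_0$.

*Successor stages.* For each $t\in T^\xi$ of length $\alpha_\xi+1$, choose $S(t)\le T^\xi_t$ in $D_{\alpha_\xi}$. Put $T^{\xi+1}=\bigcup_tS(t)$. Properties (R1) and (R2) are clear. There are fewer than $\kappa$ such $t$. Intersecting $C_\xi$ with the clubs of the trees $S(t)$, above $\alpha_\xi$, gives $C_{\xi+1}$. Also
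$$E_i(T^{\xi+1})\supseteq\bigcap_tE_i(S(t))\in F_i.$$
Let $\alpha_{\xi+1}=\min C_{\xi+1}$.

*Limit stages $\eta<\kappa$.* Put
$$T^\eta=\bigcap_{\xi<\eta}T^\xi,\qquad \alpha_\eta=\sup_{\xi<\eta}\alpha_\xi,\qquad C_\eta=\Big(\bigcap_{\xi<\eta}C_\xi\Big)\setminus\alpha_\eta.$$
Then $\alpha_\eta\in C_\eta$. At lengths below $\alpha_\eta$, the successor sets are eventually constant. At a length $\alpha\ge\alpha_\eta$, we intersect a decreasing sequence of $\eta\le\alpha$ successor sets. So $T^\eta$ is a condition, by the argument of Lemma 3.5.

Finally, put $T^*=\bigcap_{\xi<\kappa}T^\xi$ and $C=\{\alpha_\xi:\xi<\kappa\}$. The agreement between the trees gives (R1) and (R2), and shows that $C$ witnesses (R3).

For (R4), fix $i$. Suppose $\alpha$ is inaccessible, $\alpha_\alpha=\alpha$, and $\alpha\in E_i(T^\xi)$ for every $\xi<\alpha$. If $d_\alpha\in T^*$, then
$$d_\alpha{}^\frown i^\alpha\in\bigcap_{\xi<\alpha}T^\xi=T^\alpha.$$
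This sequence has length $\alpha_\alpha+1$, so it belongs to $T^*$. Thus $E_i(T^*)$ includes the diagonal intersection of the sets $E_i(T^\xi)$ modulo a club, and so it lies in $F_i$.

The conclusion follows because each $D_\alpha$ is open. ∎

Apply the lemma to the sets of conditions deciding the values of a function. We find that for every $h:\kappa\to V_2$ in $V_2[d]$, there are a club $C\in V_2$ and a function $\Phi\in V_2$ on $\mathbb T$ with
$$h(\alpha)=\Phi(d\restriction(\alpha+1))\quad\text{for all }\alpha\in C.\tag{3}$$

**Lemma 3.7.** *Let $i<\kappa^+$ and $Y\in F_i$. In $V_2[d]$ there is a club $C$ such that, for inaccessible $\alpha\in C$,*
$$d(\alpha)=i^\alpha\ \Longrightarrow\ \alpha\in Y\text{ and }d\restriction\alpha=d_\alpha.$$

*Proof.* Let $T\in\mathbb R$, with $C$ as in (R3). For each $t\in T$ of inaccessible length $\alpha\in C$, delete $t^\frown i^\alpha$ and all its extensions, unless $\alpha\in Y$ and $t=d_\alpha$.

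The resulting tree $T'$ satisfies (R1)–(R3), because we removed at most one point from each co-bounded successor set. We have $E_i(T')\supseteq E_i(T)\cap Y$. For $l\ne i$, we have
$$E_l(T')\supseteq E_l(T)\cap\{\alpha:l^\alpha\ne i^\alpha\}.$$
So $T'$ is a condition, and it forces the conclusion. ∎

Let $\mathbb Q_\kappa$ be the first step followed by $\dot{\mathbb R}$. We use the dense set of pairs $(u,T)$ with $T\in V_1$ and $u\Vdash\check T\in\dot{\mathbb R}$. Then $\mathbb Q_\kappa\subseteq H(\kappa^{++})^{V_1}$, and $\mathbb Q_\kappa$ is $\nu$-good for all $\nu<\kappa$. The definition of $\mathbb P_{\kappa+1}$, including whether $\kappa$ is active, depends only on $H(\kappa^{+3})^V$.

### 3.4 Basic properties

Every iterand at a stage $\alpha>0$ is $\nu$-good for all $\nu<\alpha$. Replace each iterand by a witnessing dense set together with its top element. The usual closure theorem for Easton iterations then gives:

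**Tail closure.** *Let $\beta$ be a successor ordinal or a singular cardinal. Each quotient $\mathbb P_\gamma/G_\beta$ is $\nu$-good for every $\nu$ below the first nontrivial stage $\ge\beta$.*

In particular, $\mathbb P$ has increasingly closed tails and so preserves ZFC.

**Proposition 3.8.** *$\mathbb P$ and its initial segments preserve cofinalities and GCH, and $\mathbb P$ forces $V=\mathrm{HOD}$.*

*Proof.* First consider $\mathbb Q_\kappa$ over $V_1$. If $\kappa$ is active, then $\mathbb A$ adds no $\kappa$-sequences, preserves $\kappa^{++}$, and has size at most $\kappa^{++}$. So it preserves cofinalities, and GCH is in question only at $\kappa^+$. Enumerate $\mathbb A$ in order type at most $\kappa^{++}$. Each subset of $\kappa^+$ in $V_2$ is determined by $\kappa^+$ members of $K$, whose indices are bounded below $\kappa^{++}$. It therefore has a name of size $\kappa^+$ in $V_1$, and there are only $\kappa^{++}$ such nice names.

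The poset $\mathbb R$ adds no sequences of length less than $\kappa$ and has size at most $\kappa^+$. Apply (3) to $h(\alpha)=f\restriction\alpha$. For $f:\kappa\to\kappa^+$, this shows that $f$ is bounded. For $f:\kappa\to2$, it shows that there are only $\kappa^+$ possibilities for $f$. Hence $\mathbb R$ preserves cofinalities and GCH.

Now argue by induction along the iteration. For inaccessible $\kappa$, singular $\mu$ and coding points $c$, we have
$$|\mathbb P_\kappa|=\kappa,\qquad|\mathbb P_{\kappa+1}|\le\kappa^{++},\qquad|\mathbb P_\mu|\le\mu^+,\qquad|\mathbb P_{c+1}|\le c^+.$$
So for every regular $\rho$, the poset $\mathbb P_{\rho+1}$ is a forcing of size at most $\rho$ followed by at most one nontrivial iterand. That iterand preserves cofinalities and GCH, and later stages add no $\rho$-sequences. Hence no larger cofinality is changed to $\rho$, and $2^\rho=\rho^+$.

For singular $\mu$, all new $\mathrm{cf}(\mu)$-sequences are added by a forcing of size less than $\mu$. Thus $2^\mu=\mu^{\mathrm{cf}(\mu)}=\mu^+$ in the extension.

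Finally we argue as in [3]. Let $\langle c_\xi:\xi\in\mathrm{Ord}\rangle$ enumerate the coding points. Let $x\subseteq\delta$ be a set of ordinals in $V[G]$, and choose $\beta$ with $x\in V[G_\beta]$. Given a condition, choose $\eta$ with $c_\eta$ above $\beta$, $\delta$ and its support. Extend the condition so that, for $\xi<\delta$, it selects $\diamondsuit^*_{c_{\eta+\xi}}$ if $\xi\in x$ and its negation otherwise. The support remains Easton. Stages after $c$ add no subsets of $c$, so they do not affect $\diamondsuit^*_c$. By density, $x$ is ordinal definable in $V[G]$. ∎

This proves part (1) of the Main Theorem.

## 4. The Mitchell order is linear

Let $\kappa$ be measurable in $V[G]$. Then $\kappa$ is inaccessible in $V$, and we use the notation of Section 3. Put $V_3=V[G_{\kappa+1}]=V_2[d]$. By tail closure, $V_3$ and $V[G]$ have the same $H(\kappa^{++})$. They therefore have the same normal measures on $\kappa$ and the same Mitchell order on them. We work in $V_3$.

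Let $a$ be a candidate of colour $i$, and let $Y\subseteq\kappa$. Say that a local code $\varphi$ *describes $Y$ over $a$* if there is $S\subseteq\mathbb T$ in $V_1$ such that

- $Y$ agrees on a club with $\{\alpha:d\restriction(\alpha+1)\in S\}$, and
- $L_\varphi$ agrees modulo $H_a$ with $\{\alpha\text{ inaccessible}:d_\alpha{}^\frown i^\alpha\in S\}$.

Every $Y$ has such a description. Indeed, (3) gives a set $S\in V_2$ satisfying the first clause, and $S\in V_1$ because $|\mathbb T|=\kappa$. The set in the second clause then belongs to $V_1$, so the definition of a candidate supplies $\varphi$.

**Proposition 4.1.** *Let $W$ be a normal measure on $\kappa$ in $V_3$. Then $\kappa$ is active, and there is $a\in\mathcal X$ with the following properties, where $U=U_a$.*

(a) *$N_a\subseteq\mathrm{Ult}(V_3,W)$ and $g\in\mathrm{Ult}(V_3,W)$.*

(b) *$G_\kappa$, $K\cap N_a$ and $d$ determine an $M_U$-generic filter $G^a$ for the first $\kappa+1$ stages of $j_U(\mathbb P_\kappa)$.*

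(c) *If $\varphi$ describes $Y$ over $a$, then*
$$Y\in W\iff G^a\cap j_U(\varphi)(\kappa)\ne\emptyset.$$

*Proof.* Let $j$ be the ultrapower embedding by $W$.

*Step 1: finding the candidate.* Put $i=j(d)(\kappa)$, so $i<\kappa^+$. Then $d(\alpha)=i^\alpha$ for $W$-almost all $\alpha$. Since $W$ contains the clubs and the set of inaccessibles, Lemma 3.7 gives $F_i\subseteq W$ and
$$d\restriction(\alpha+1)=d_\alpha{}^\frown i^\alpha\quad\text{for }W\text{-almost all }\alpha.\tag{4}$$
In particular, $\emptyset$ is not $i$-listed. So $g$ is not the set of all patterns, and $\kappa$ is active.

By tail closure and Fact 2.1, $j\restriction H(\chi)^V$ is an embedding at $\kappa$. Let $M$ be its target, $U=W\cap V$ its derived measure, and $k$ the factor map. Lemma 3.3 gives $a\in\mathcal X$ with $U_a=U$, $i_a=i$ and $H_a\subseteq W$.

*Step 2: the generic at $\kappa$ in the ultrapower.* The filter $j(G_\kappa)$ is $M$-generic for $j(\mathbb P_\kappa)$ and begins with $G_\kappa$. Let $g'$ and $d'$ be the objects it adds at stage $\kappa$.

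By (4), $d'=d$. The models $M[G_\kappa]$ and $V_1$ have the same patterns, and $\kappa\in j(Z_x)$ for every pattern $x$. Hence $g'=g$. Together with (1), this proves (a).

Since $g'$ is not the set of all patterns, $\kappa$ is active in $M[G_\kappa]$. By elementarity it is active in $M_U[G_\kappa]$. Let $K'$ be the $M[G_\kappa]$-generic filter for the first step at stage $\kappa$. Lemma 3.2, applied in both $M[G_\kappa]$ and $V_1$, gives
$$K'=K\cap M[G_\kappa].$$

*Step 3: $K\cap N_a$ is generic over $M_U[G_\kappa]$.* It is a filter on $\mathbb A\cap N_a$, because it is closed under finite coordinatewise unions. Let $D\in M_U[G_\kappa]$ be dense in $\mathbb A\cap N_a$.

If $a\in M[G_\kappa]$, then $(\emptyset,\{a\})\in K'$. By Lemma 3.4, $K'$ meets $D$.

Suppose instead that $a\notin M[G_\kappa]$. For any $b\in\mathcal X\cap M[G_\kappa]$, Lemma 3.1 gives $N_b\subseteq M[G_\kappa]$. Thus $b\ne a$ and $a\notin N_b$. Since $\mathcal X$ is a chain, $b\in N_a$. By the closure of $N_a$ it follows that $K'\subseteq N_a$. Now $K'$ meets $k(D)$, so it meets $k(D)\cap N_a=D$.

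*Step 4: computing $W$.* By Step 3 and (1), $k$ lifts to
$$k:M_U[G_\kappa][K\cap N_a]\to M[G_\kappa][K'].$$
Both models are contained in $V_2$, have the same $H(\kappa^+)$ as $V_1$, and have $g$ as their generic set of patterns. So both compute the second step as $\mathbb R$. The filter (2) is generic over both models, and $k$ fixes it pointwise. Since $d'=d$, it is also the filter that $j(G_\kappa)$ uses for this step. This proves (b), and $k$ lifts to
$$k:M_U[G^a]\to M[j(G_\kappa)\restriction(\kappa+1)].$$

Suppose $\varphi$ describes $Y$ over $a$. By (4) and $H_a\subseteq W$, the sets $Y$ and $L_\varphi$ agree modulo $W$. Therefore
$$
\begin{aligned}
Y\in W&\iff\kappa\in j(L_\varphi)\\
&\iff\big(j(G_\kappa)\restriction(\kappa+1)\big)\cap j(\varphi)(\kappa)\ne\emptyset\\
&\iff G^a\cap j_U(\varphi)(\kappa)\ne\emptyset.
\end{aligned}
$$
The last equivalence holds by the elementarity of $k$. ∎

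*Proof of part (2) of the Main Theorem.* Let $W\ne W'$ be normal measures on $\kappa$, with candidates $a,b\in\mathcal X$ as in Proposition 4.1. By (c), the candidate determines the measure, so $a\ne b$. Since $\mathcal X$ is a chain, we may assume $a\in N_b$.

Let $M'=\mathrm{Ult}(V_3,W')$. By (a), $M'$ contains $a$, $g$ and $H(\kappa^+)^V$. It also contains $H(\kappa^+)^{V_3}$, and hence $G_\kappa$ and $d$. From these sets $M'$ computes:

- $H(\kappa^+)^{V_1}$, and the relation "$\varphi$ describes $Y$ over $a$";
- $U_a$, the ultrapower $\mathrm{Ult}(V_\kappa,U_a)$ as formed in $V$, and the map $\varphi\mapsto j_{U_a}(\varphi)(\kappa)$;
- $N_a$, then $K\cap N_a$ by Lemma 3.2, and then $G^a$.

So (c) defines $W$ inside $M'$. Hence $W\lhd W'$. ∎

## 5. Preservation of large cardinals

To show that some extension of $p$ forces a statement, it suffices to produce a generic filter that contains $p$ and makes the statement true. We build such filters in successive steps. Each step is generic over the full extension of $V$ obtained so far.

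### 5.1 Lifting through the critical stage

**Lemma 5.1.** *Let $j:H(\chi)\to M$ be an embedding at $\kappa$, with $M$ closed under $\kappa^{++}$-sequences. Suppose $p\in j(\mathbb P_\kappa)$ has the form $j(f)(\kappa)$. Then $\mathbb P_{\kappa+1}$ is an initial segment of $j(\mathbb P_\kappa)$, and some $q\le p$ in $j(\mathbb P_{\kappa+1})$ forces*
$$j[\dot J\restriction(\kappa+1)]\subseteq\dot J,$$
*where $\dot J$ names the generic filter.*

*Proof.* The first assertion holds because $H(\kappa^{+3})\subseteq M$. Let $U$ be the derived measure, $k:M_U\to M$ the factor map, and $\mathcal H=\mathrm{ran}(k)$. Then $\mathcal H\prec M$, $p\in\mathcal H$, and $\mathcal H$ contains all its subsets of size at most $\kappa$.

*Step 1: a condition that decides the lift.* In $M$, factor $j(\mathbb P_\kappa)$ as $\mathbb P_{\kappa+1}*\dot{\mathbb S}$. By tail closure there is a name $\dot E\in\mathcal H$ for a dense set witnessing that $\dot{\mathbb S}$ is $\kappa^+$-good. Enumerate the nice $\mathbb P_\kappa$-names for subsets of $\kappa$ as $\langle\dot Y_\xi:\xi<\kappa^+\rangle$.

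Recursively choose $\mathbb P_{\kappa+1}$-names $\dot r_\xi\in\mathcal H$ for which the following are forced:

- $\dot r_\xi\in\dot E$;
- $\dot r_\xi$ extends the part of $p$ above stage $\kappa$ and all earlier $\dot r_\zeta$;
- $\dot r_\xi$ decides whether $\kappa\in j(\dot Y_\xi)$.

This is possible because $\mathcal H\prec M$ and the set of earlier names belongs to $\mathcal H$. The whole sequence belongs to $M$. Let $\dot r\in M$ name a lower bound for it.

*Step 2: a candidate.* Take a generic $G_\kappa$ containing $p\restriction\kappa$. In $V_1$, let $H$ consist of the sets $\dot Y^{G_\kappa}\subseteq\kappa$ such that
$$(1,\dot r)\Vdash\kappa\in j(\dot Y),$$
where the forcing is $\mathbb Q_\kappa*\dot{\mathbb S}$ over $M[G_\kappa]$. Every generic for this forcing gives a lift of $j$ to $H(\chi)[G_\kappa]$. So the definition does not depend on the choice of $\dot Y$, and $H$ is a proper filter with $H\cap V=U$.

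Fix $\xi<\kappa^+$. The set
$$\{v\in\mathbb P_{\kappa+1}:(v,\dot r_\xi)\Vdash\kappa\in j(\dot Y_\xi)\}$$
belongs to $\mathcal H$, so it equals $j(\varphi)(\kappa)$ for some local code $\varphi$. Consider a lift of $j$ whose generic contains the value of $\dot r$. Since $\dot r_\xi$ decides whether $\kappa\in j(\dot Y_\xi)$, this lift satisfies
$$\kappa\in j(\dot Y_\xi^{G_\kappa})\iff\kappa\in j(L_\varphi).$$
Thus $\dot Y_\xi^{G_\kappa}$ and $L_\varphi$ agree modulo $H$. So $(i,H)$ is a candidate for every $i<\kappa^+$. These candidates lie in $M[G_\kappa]$, which includes $H(\kappa^{+3})^{V_1}$.

Given any $u=(s,X)\in\mathbb A\cap N_U$, choose a colour $i$ that occurs in no pattern of $s$. Since $X\subseteq N_U$, the pair
$$u^+=(s,X\cup\{(i,H)\})$$
is a condition extending $u$.

*Step 3: $\kappa$ is active.* Suppose not. Then $\kappa$ is inactive in $M[G_\kappa]$, and hence in $M_U[G_\kappa]$. In the latter model, choose $u$ and $\dot h$ such that $u$ forces that $\dot h$ maps $\kappa^+$ onto $\delta=(\kappa^{++})^{M_U}$. By elementarity, $u$ forces in $\mathbb A$ that $k(\dot h)$ maps $\kappa^+$ onto $\kappa^{++}$.

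Fix $\xi<\kappa^+$. By Lemma 3.4, the conditions in $\mathbb A\cap N_U$ that extend $u$ and decide $\dot h(\xi)$ are predense below $u^+$. If such a condition forces $\dot h(\xi)=\gamma$, then $\gamma<\delta$. By (1), the same condition forces $k(\dot h)(\xi)=\gamma$ in $\mathbb A$. So $u^+$ forces the range of $k(\dot h)$ to be contained in $\delta<\kappa^{++}$, a contradiction.

*Step 4: lifting through the first step.* Let $(u,T_0)$ be the value of $p(\kappa)$. It lies in the range of the lifted map $k$ and in $H(\kappa^{++})^{V_1}$, so it belongs to $N_U$. Form $u^+$ as above, with colour $i$.

Take a generic $K$ containing $u^+$, then a generic for $\mathbb R$ containing $T_0$, and then a generic for $\mathbb S$ containing the value of $\dot r$. Together with $G_\kappa$, these form a generic $J_0\subseteq j(\mathbb P_\kappa)$ containing $p$. Lift $j$ to
$$j:H(\chi)[G_\kappa]\to M[J_0].$$

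The original map $j\restriction H(\kappa^{++})$ belongs to $M$. Hence $j[K]\in M[J_0]$. This set is directed and has size at most $\kappa^{++}<j(\kappa)$, so its coordinatewise union is a condition in $j(\mathbb A)$. Force below it, and lift $j$ to $H(\chi)[G_\kappa][K]$.

*Step 5: lifting through the tree forcing.* We first check that
$$\kappa\in j(Y)\quad\text{for every }Y\in F_i.\tag{5}$$
Every $i$-listed set lies in $H$, because $(i,H)\in\mathcal X$. Members of $H$ satisfy (5), because $J_0$ contains the value of $\dot r$. Each $Z_x$ satisfies (5), because the set of patterns that $J_0$ adds at stage $\kappa$ is $g$. Finally, the property holds for clubs and is preserved under diagonal intersections.

Let $T$ belong to the generic filter on $\mathbb R$. Every proper initial segment of $d$ belongs to $T\subseteq j(T)$, so $d\in j(T)$ by (R1). The function that $J_0$ adds at stage $\kappa$ is $d$. By (R4) and (5), $\kappa\in j(E_i(T))$. Therefore
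$$d^\frown i\in j(T).$$

As $T$ ranges over the generic filter, the conditions $j(T)_{d^\frown i}$ form a directed family of size at most $\kappa^+$ in the target model. Each has exactly one member of length $\kappa^+$, since there is no inaccessible in $(\kappa,\kappa^+]$. By Lemma 3.5, applied at $j(\kappa)$, their intersection is a condition in $j(\mathbb R)$.

Force below this condition. The resulting generic $J\subseteq j(\mathbb P_{\kappa+1})$ contains $p$ and includes $j[G_{\kappa+1}]$. ∎

The remaining stages are handled by Silver's master condition argument, in the following form.

**Observation 5.2.** *Let $\nu<\mu$, with $\nu$ inaccessible. Suppose that an embedding $j$, defined on a model containing $\mathbb P_\mu$, has been lifted through $G_{\nu+1}$ with target $M'$. Suppose also that $G_\mu$ and $j\restriction\mathbb P_\mu$ belong to $M'$, and that $|\mathbb P_\mu|\le j(\nu^{++})$ there. Then $j$ lifts through $G_\mu$ after forcing below a suitable condition of $j(\mathbb P_\mu/G_{\nu+1})$.*

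*Proof.* Let $E$ witness that $\mathbb P_\mu/G_{\nu+1}$ is $\nu^{++}$-good, and let $G'$ be the generic for this quotient. Then $j[G'\cap E]=j[G']\cap j(E)$ belongs to $M'$. It is a directed subset of $j(E)$ of size at most $j(\nu^{++})$. Force below a lower bound for it. ∎

### 5.2 Supercompact cardinals

Let $\kappa$ be supercompact, $\theta\ge\kappa$ and $p\in\mathbb P$. Choose a singular cardinal $\mu>\theta$ with $p\in\mathbb P_\mu$, and put $\lambda=\mu^{++}$.

By Fact 2.2 there is $j:V\to M$ with critical point $\kappa$ such that $j(\kappa)>\lambda$, ${}^\lambda M\subseteq M$, and $p=j(f)(\kappa)$ for some $f:\kappa\to V_\kappa$. Then $\mathbb P_\mu$ is an initial segment of $j(\mathbb P_\kappa)$.

Apply Lemma 5.1 to $j\restriction H(\chi)$, and then Observation 5.2 with $\nu=\kappa$. We obtain a $V$-generic $J\subseteq j(\mathbb P_\mu)$ with $p\in G_\mu=J\restriction\mu$, and, in $V[J]$, a lift
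$$j:V[G_\mu]\to M[J].$$

The quotient $j(\mathbb P_\mu)/G_\mu$ is $\lambda$-good in $M[G_\mu]$. This model is closed under $\lambda$-sequences in $V[G_\mu]$, so the quotient is $\lambda$-good in $V[G_\mu]$ as well. Consequently the set
$$\{Z\in V[G_\mu]:Z\subseteq\mathcal P_\kappa(\theta)\text{ and }j[\theta]\in j(Z)\},$$
which has size at most $\lambda$, belongs to $V[G_\mu]$. It is a normal fine measure there. By tail closure it remains one after the rest of $\mathbb P$.

So some extension of $p$ forces that $\kappa$ is $\theta$-supercompact. Since $p$ and $\theta$ were arbitrary, $\mathbb P$ forces that $\kappa$ is supercompact.

### 5.3 Extendible cardinals

We need a weak form of Corazza's Laver functions for extendible cardinals [4]. We include a proof by Solovay's reflection argument.

**Lemma 5.3.** *Let $\kappa$ be extendible, $\eta>\kappa+\omega$ and $x\in V_\eta$. There are an elementary $j:V_\eta\to V_\zeta$ and $f:\kappa\to V_\kappa$ such that $\mathrm{crit}(j)=\kappa$, $j(\kappa)>\eta$ and $j(f)(\kappa)=x$.*

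*Proof.* Suppose $(\eta_0,x_0)$ is a counterexample. Choose $\eta^*>\eta_0$ of cofinality greater than $\kappa$. Let $j:V_{\eta^*}\to V_{\zeta^*}$ be elementary, with critical point $\kappa$ and $j(\kappa)>\eta^*$. The pair $(\eta_0,x_0)$ is also a counterexample in $V_{\zeta^*}$.

The set $\{j(f)(\kappa):f:\kappa\to V_{\eta^*}\}$ is an elementary submodel of $V_{\zeta^*}$ containing $\kappa$. It therefore contains a pair $(\eta,x)$ which is a counterexample in $V_{\zeta^*}$ with $\eta$ least. In particular $\eta\le\eta_0$.

Since $x\in V_{j(\kappa)}$, we can write $x=j(f)(\kappa)$ with $f:\kappa\to V_\kappa$. Then $j\restriction V_\eta$ and $f$ belong to $V_{\zeta^*}$, and they show that $(\eta,x)$ is not a counterexample there. This is a contradiction. ∎

Let $\kappa$ be extendible, $\theta>\chi$ and $p\in\mathbb P$. Choose a singular cardinal $\mu>|V_\theta|$ with $p\in\mathbb P_\mu$. Apply Lemma 5.3 to $p$ with a sufficiently large $\eta$, and restrict the resulting embedding to
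$$j:H(\mu^{++})\to H(j(\mu)^{++}).$$
We have $j(\kappa)>\mu^{++}$ and $j(\mathbb P_\mu)=\mathbb P_{j(\mu)}$.

Lemma 5.1 and Observation 5.2 give a generic $G_{j(\mu)}$ containing $p$, together with a lift
$$j:H(\mu^{++})[G_\mu]\to H(j(\mu)^{++})[G_{j(\mu)}].$$
Extend $G_{j(\mu)}$ to a generic $G\subseteq\mathbb P$. By tail closure, the domain and target of this lift are $H(\mu^{++})^{V[G]}$ and $H(j(\mu)^{++})^{V[G]}$. Its restriction is an elementary embedding $V_\theta^{V[G]}\to V_{j(\theta)}^{V[G]}$ in $V[G]$, with critical point $\kappa$ and $j(\kappa)>\theta$.

Since $p$ and $\theta$ were arbitrary, $\mathbb P$ forces that $\kappa$ is extendible. This completes part (3).

### 5.4 Rank-into-rank embeddings

Let $j:V_\lambda\to V_\lambda$ be as in part (4). Put $\kappa_0=\mathrm{crit}(j)$ and $\kappa_{n+1}=j(\kappa_n)$. By Kunen's inconsistency theorem, $\lambda=\sup_n\kappa_n$.

We choose $q_n\in\mathbb P_{\kappa_n+1}$ for $n\ge1$ such that
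$$q_{n+1}\restriction(\kappa_n+1)=q_n,\qquad q_n\Vdash j[\dot G_{\kappa_{n-1}+1}]\subseteq\dot G_{\kappa_n+1}.$$
Lemma 5.1, with $p$ trivial, gives $q_1$. Given $q_n$, apply Observation 5.2 with $\nu=\kappa_{n-1}$ and $\mu=\kappa_n+1$. Its size hypothesis holds because
$$|\mathbb P_{\kappa_n+1}|\le\kappa_n^{++}=j(\kappa_{n-1}^{++}).$$
Append to $q_n$ a name for the resulting master condition to obtain $q_{n+1}$.

An inverse limit is taken at $\lambda$, so $q=\bigcup_nq_n$ is a condition. Suppose $q\in G$. The lifts cohere, and their union $j^*$ maps $V_\lambda^{V[G]}$ into itself. It maps each $V_{\kappa_n}^{V[G]}$ elementarily into $V_{\kappa_{n+1}}^{V[G]}$.

The map $j^*$ is the identity on $V_{\kappa_0}^{V[G]}$, so $V_{\kappa_0}^{V[G]}\prec V_{\kappa_1}^{V[G]}$. Applying $j^*$ repeatedly shows that the structures $V_{\kappa_n}^{V[G]}$ form an elementary chain with union $V_\lambda^{V[G]}$. Hence $j^*$ is elementary. This proves part (4) and completes the proof of the Main Theorem. ∎
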